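\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand\E{\mathcal E}\newcommand\F{\mathcal F}\newcommand\K{\mathcal K}
\newcommand\M{\mathcal M}\newcommand\N{\mathcal N}\newcommand\Y{\mathcal Y}
\newcommand\I{\mathcal I}\newcommand\HH{\mathcal H}
\newcommand\Ql{\bar{\mathbf Q}_l}
\newcommand\Fr{\operatorname{Fr}}\newcommand\Tr{\operatorname{Tr}}
\newcommand\rk{\operatorname{rk}}\newcommand\vol{\operatorname{vol}}
\newcommand\Den{\operatorname{Den}}\newcommand\Bun{\operatorname{Bun}}
\newcommand\Hom{\operatorname{Hom}}\newcommand\Hk{\operatorname{Hk}}
\newcommand\para[1]{\par\medskip\textbf{#1}\ }
\newcommand\stm[2]{\par\medskip\noindent\textbf{#1}\ {\itshape #2}\par\medskip}

\begin{document}
\title[Higher Siegel--Weil formula]{Higher Siegel--Weil formula for orthogonal groups in Weil's range of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
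Let $X$ be a smooth projective curve over a finite field of odd characteristic, and $G$ an unramified special orthogonal group in $m$ variables over $X$. A symmetric form $a$ on a vector bundle of rank $n$ determines a special cycle on the stack of $G$-shtukas with $r$ legs. We prove that its arithmetic volume is given by the $r$-th derivative of the $a$-th Fourier coefficient of a Siegel Eisenstein series, whenever $m\ge 2n-\rk a+3$. For $m>2n+2$ this covers the whole Fourier expansion, including singular terms of every corank. The volume is defined as a trace, following Feng, Yun and Zhang. For $n=m-2$ and geometrically anisotropic complement, the cycle is proper and we obtain the same formula for its degree.
\end{abstract}
\maketitle

\begin{center}{\sc Introduction}\end{center}
\medskip

In [FYZ1], Feng, Yun and Zhang proved a Siegel--Weil formula for derivatives of arbitrary order over function fields. They considered special cycles of virtual dimension zero on the stack of unitary shtukas with $r$ legs. The degree of such a cycle is the $r$-th central derivative of a non-singular Fourier coefficient of a Siegel Eisenstein series. Feng, Howard and Mkrtchyan [FHM] extended this to coefficients of corank one. At the other extreme, [FYZ3] attaches an arithmetic volume to the whole stack of shtukas and computes it by derivatives of Artin $L$-functions. Between these two ends lie the cycles of intermediate codimension and the coefficients of higher corank. To our knowledge, no general formula for them was known. The problem of finding orthogonal analogues of the higher derivative formula and of the singular term formula was raised by Li and Zhang [LZ, \S1.1].

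In this paper we treat orthogonal groups, throughout the range $m>2n+2$ in which Weil [W] proved the classical formula. Let $G$ be an unramified form of $SO_m$ over a curve, and $a$ a symmetric form on a vector bundle $\E$ of rank $n$. The corresponding special cycle has virtual dimension $r(m-n-1)$. Let $\vol^r(\E,a)$ be its volume with respect to the tautological line bundles. We prove that
\begin{equation*}
\tag{*}
\vol^r(\E,a)=(1+(-1)^r)\Bigl(\frac{2}{\log q}\frac{d}{ds}\Bigr)^r\mathbf E_a(\E,s)\Big|_{s=0}.
\end{equation*}
Here $\mathbf E_a$ is a Fourier coefficient of the normalized Siegel Eisenstein series of genus $n$, and $s=0$ is the Siegel--Weil point. The formula holds if $m\ge 2n-\rk a+3$ (Theorem 2.4). In particular it holds for every $a$ if $m>2n+2$, and for every non-singular $a$ if $n\le m-3$. These cycles are in general not proper, and as in [FYZ3] the volume is defined by the trace which appears in the Lefschetz formula. We also prove (*) for $n=m-2$ when the complement of $a$ is geometrically anisotropic. In that case the volume is the degree of a zero-cycle on a proper stack (Proposition 7.2).

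There are two difficulties. The proof in [FYZ1] uses Springer theory for hermitian torsion sheaves. Torsion sheaves with a symmetric pairing are modelled instead on the symmetric space $GL_d/O_d$, where a generic element stabilizes no isotropic flag. Here we use the idea of Shoji and Yang [SY]. They work with $\theta$-stable parabolic subgroups nevertheless, and measure the excess of self-adjoint over skew-adjoint directions by a small subgroup $\mathscr D$. The resulting dimension estimate is what makes the Hitchin map in rank $m-1$ small. The same excess enters the count which identifies the cohomology of this map with the Siegel series.

The second difficulty is that, for smaller $n$ or singular $a$, the Hitchin fibres are no longer of finite type. We approximate them by adding very negative line bundles to $\E$ until the rank is $m-1$. This changes the Hecke operator by a multiple of a second operator, whose eigenvalues turn out to be $\pm2$. From this we recover the joint spectrum of the Hecke operator and Frobenius.

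Several other ideas are borrowed. The comparison of two perverse sheaves on a Hitchin base, and the eigenvalues $d-2i$, follow the pattern of [YZ] and [FYZ1]. The Fourier transforms of the square-zero orbits used in \S3 were determined over $\mathbf C$ by Chen, Vilonen and Xue [CVX]. Approximation by sections of ample twists goes back to [BGL], and the convergence argument in 5.2 is modelled on Behrend [B]. For related recent work, see [CZ] on singular terms of the first derivative over $\mathbf Q$, and [Wa] on diagonal cycles on shtukas.

\medskip\noindent{\bf Contents}

\noindent Introduction\\
1. Preliminaries on Siegel series\\
2. Volumes of special cycles\\
3. Sheaves on the space of self-adjoint operators\\
4. The Hitchin map in rank $m-1$\\
5. Approximation\\
6. Determination of the volumes\\
7. Proper special cycles\\
Appendix

\section{Preliminaries on Siegel series}

\para{1.1.}
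Let $k=\mathbf F_q$ with $q$ odd, $k_\nu$ its extension of degree $\nu$, and $\psi$ a non-trivial character of $k$. Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $k$, with function field $F$ and canonical bundle $\omega$. Cohomology is taken over $\bar k$ with coefficients in $\Ql\simeq\mathbf C$, and $\Fr$ is the geometric Frobenius. For a stack locally of finite type, $H^j_c$ is the inductive limit over quasi-compact open substacks. Tate twists of cycle classes are omitted.

A \emph{form} on a vector bundle $\E$ is a symmetric map $a:\E\to\E^\vee=\E^*\otimes\omega$. Its generic rank is denoted by $\rk a$, and $a$ is \emph{non-singular} if $\rk a=\rk\E$. An \emph{orthogonal bundle} is a bundle with a form which is an isomorphism. We fix an orthogonal bundle $\F_\circ$ of rank $m\ge3$, and put $G=SO(\F_\circ)$, $\delta=\det\F_\circ$. Then $\Bun_G$ classifies orthogonal bundles $\F$ of rank $m$ together with an isomorphism $\det\F\simeq\delta$ compatible with the forms. By Riemann--Roch, $\chi(\E^*\otimes\F)=-m\deg\E$.

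\para{1.2.}
Let $\mathcal R_j$ be the scheme of pairs $R$ consisting of a torsion quotient $M_R$ of $\E^*$ of length $j$ and a perfect symmetric pairing on $M_R$ with values in $F/\mathcal O_X$. The $k$-points of $\coprod_j\mathcal R_j$ are the principal parts of sections of $S^2\E$. Taking residues gives a number $\langle a,R\rangle\in k$ and a quadratic form $\theta_R$ on $M_R\otimes\F_\circ$. The Siegel series is
\begin{equation*}
\tag{1.2.1}
\alpha(T;\E,a)=\sum_{j\ge0}q^{-mj}T^j\sum_{R\in\mathcal R_j(k)}\ \sum_{y\in M_R\otimes\F_\circ}\psi\bigl(\theta_R(y)-\langle a,R\rangle\bigr).
\end{equation*}
It is an Euler product $\prod_v\alpha_v(T^{\deg v})$ over the closed points of $X$. If $a$ is non-singular, $\alpha_v(q_v^{-l})$ is the density of representations of $\E_v$ by the sum of $\F_{\circ,v}$ and $l$ hyperbolic planes. Put $\Lambda(T)=\prod_v\Lambda_v(T^{\deg v})$, where
\[
\Lambda_v(T)^{-1}=(1-\varepsilon_vq_v^{-m/2}T)\prod_{1\le i<m/2}(1-q_v^{-2i}T^2).
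\]
Here $\varepsilon_v=0$ if $m$ is odd. If $m$ is even, $\varepsilon_v=1$ or $-1$ according as $\F_{\circ,v}$ is split or not. The orders of the finite orthogonal groups show that $\Lambda_v^{-1}$ is the value of $\alpha_v$ on any unimodular lattice of rank $m-1$.

\para{1.3.}
Assume that $\rk\E=m-1$ and that $a$ is non-singular. Let $D$ be the divisor of $\det a$. It has degree $d=(m-1)(2g-2)-2\deg\E$. The line bundle $\mathcal L=\det\E\otimes\delta^{-1}\otimes\omega$ carries the form $\det a$. Put
\[
Q=\E^\vee/\E,\qquad \N=\mathcal L^\vee/\mathcal L,\qquad \Den_v=\Lambda_v\alpha_v.
\]
Both $Q$ and $\N$ have perfect symmetric pairings with values in $(\omega\otimes F)/\omega$, and $\N$ is invertible on $D$. These definitions make sense on any smooth curve and for any $m\ge1$.

\stm{Lemma 1.4.}{{\rm(i)} $\Den_v$ depends only on the pair $(Q_v,\N_v)$, and equals $1$ if $Q_v=0$.

{\rm(ii)} If $v$ has multiplicity one in $D$, then $\Den_v(T)=1+s_vT$, where $s_v=1$ or $-1$ according as the plane $Q_v\oplus\N_v$ is split or not.}

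\begin{proof}
Write $\E_v=L_0\perp L_1$, where $L_0$ is unimodular and $L_1$ has no unimodular summand. Write $\F_{\circ,v}=L_0\perp H_1$. The density of $L_0\perp L_1$ in $\F_{\circ,v}$ is the density of $L_0$ times the density of $L_1$ in $H_1$, also after adding hyperbolic planes. The same applies to $\Lambda_v^{-1}$. So we may replace $(\E_v,\F_{\circ,v})$ by $(L_1,H_1)$. Now $Q_v$ determines $L_1$. If $Q_v\ne0$, then $\N_v$ determines $\det L_1/\det H_1$ up to squares of units, and hence determines $H_1$. This gives (i).

In (ii), $H_1$ has rank $2$ and is split exactly when $s_v=1$. The density is the number of non-zero isotropic vectors modulo $v$, divided by $q_v^{2l+1}$. This equals $(1-s_vq_v^{-1}T)(1+s_vT)$ for $T=q_v^{-l}$.
\end{proof}

\para{1.5.}
Let $\mathbf A$ be the ring of adeles, and $\Omega$ the Weil representation of $Mp_{2n}(\mathbf A)$ on functions on $(\F_\circ\otimes\mathbf A)^n$. Let $\phi$ be the characteristic function of the integral points, and $P$ the Siegel parabolic subgroup. Put
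\[
E(h,s)=\sum_{\gamma\in P(F)\backslash Sp_{2n}(F)}(\Omega(\gamma h)\phi)(0)\,|\gamma h|^s,
\]
where $|h|$ is the absolute value of the determinant of the $GL_n$-component of $h$ in the Iwasawa decomposition. Let $h$ lie over an element of $GL_n(\mathbf A)$ which represents $\E$. We denote by $E_a(\E,s)$ the $a$-th Fourier coefficient of $E$ at $h$, divided by $(\Omega(h)\phi)(0)$.

The cosets $\gamma$ correspond to Lagrangian subbundles $\E'$ in a symplectic extension of $\E^*$ by $\E$. Put $\K=\E'\cap\E$ and $\bar\E=\E/\K$. Then $\E'$ determines a principal part $R\in\mathcal R_j$ for $\bar\E$, and $\deg\E'=\deg\E-2\deg\bar\E-j$. The integral points of $S^2\bar\E$ and of $\bar\E^*\otimes\F_\circ$ have Tamagawa measures $q^{\chi(S^2\bar\E)}$ and $q^{-m\deg\bar\E}$. Hence the usual unfolding gives
\begin{equation*}
\tag{1.5.1}
E_a(\E,s)=q^{s\deg\E}\sum_{\K\subset\ker a}q^{\chi(S^2\bar\E)-(m+2s)\deg\bar\E}\,\alpha(q^{-s};\bar\E,a),
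\end{equation*}
where $\K$ runs over subbundles. We use the Eisenstein series only through this formula. Put
\[
\mathbf E_a(\E,s)=q^{(m/2+s)(m-1)(g-1)}\Lambda(q^{-s})E_a(\E,s).
\]
The normalizing factor depends on neither $\E$ nor $a$.

\section{Volumes of special cycles}

\para{2.1.}
Let $\Hk$ be the stack of $(x,\F_0,\F_1)$, where $x\in X$, and $\F_0,\F_1\in\Bun_G$ are identified away from $x$ in such a way that $\F^\flat=\F_0\cap\F_1$ has colength one in each. Put $\ell_i=\F_i/\F^\flat$, and let $h_i:\Hk\to\Bun_G$ be the projections. For either $i$, $\Hk$ is the bundle over $X\times\Bun_G$ of isotropic lines in $\F_{i,x}$, and $\ell_i$ restricts to $\mathcal O(1)$ on these quadrics. So $h_i$ is smooth and proper of relative dimension $m-1$. The residue of the form gives $\ell_0\otimes\ell_1\simeq\mathcal O$. Put $c=c_1(\ell_1)=-c_1(\ell_0)$, and let $\xi\in H^2(X)$ be the class of a point.

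\para{2.2.}
Let $\E$ have rank $n<m$. Let $\M(\E)$ be the stack of pairs $(\F,t:\E\to\F)$, and $\M(\E,a)$ the closed substack on which $t$ pulls the form back to $a$. Let $\HH$ be the stack of $(x,\F_0,\F_1,t:\E\to\F^\flat)$. It has two proper maps $h_0,h_1$ to $\M(\E)$. A locally closed substack $\Y\subset\M(\E)$ is called \emph{stable} if $h_0^{-1}\Y=h_1^{-1}\Y$. We denote this inverse image by $\HH_\Y$. For example, $\M(\E,a)$ is stable.

Put $\mathcal W=\Y\times_{\Bun_G,h_1}\Hk$. Then $\HH_\Y\subset\mathcal W$ is the zero locus of a section of $\E^*_x\otimes\ell_1$. Let $\epsilon\in H^{2n}_{\HH_\Y}(\mathcal W)$ be its localized Euler class. For a polynomial $\eta$ of degree $m-n-1$ in $c$ and $\xi$, define
\[
\Gamma_\eta:\ H_c^j(\Y)\xrightarrow{h_0^*}H_c^j(\HH_\Y)\xrightarrow{\cup\,\epsilon\eta}H_c^{j+2(m-1)}(\mathcal W)\xrightarrow{h_{1!}}H_c^j(\Y).
\]
This operator commutes with $\Fr$, and with the long exact sequences of decompositions into stable substacks. The construction works in families. If $\pi:\Y\to Y$ satisfies $\pi h_0=\pi h_1$, where $\E$ may vary over $Y$, then $\Gamma_\eta$ acts on $R\pi_!\Ql$ compatibly with base change. We put $\Gamma=\Gamma_\eta$ for $\eta=c^{m-n-1}$.

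\para{2.3.}
The special cycle $\mathcal Z^r(\E,a)$ is the stack of chains of $r$ modifications in $\HH$, starting at a point of $\M(\E,a)$ and ending at its image under Frobenius. It maps to the stack of $G$-shtukas with $r$ legs. Each leg carries a copy of $\ell_1$. Following [FYZ3], which treats $n=0$, we define the volume of $\mathcal Z^r(\E,a)$ with respect to these line bundles by
\begin{equation*}
\tag{2.3.1}
\vol^r(\E,a)=\sum_j(-1)^j\Tr\bigl(\Fr\circ\Gamma^r,\ H_c^j(\M(\E,a))\bigr).
\end{equation*}
We consider the following conditions.

\smallskip\noindent
(W1) \ $m\ge2n-\rk a+3$.

\noindent
(W2) \ $n=\rk a=m-2$, and the orthogonal complement of $(\E,a)$ in a quadratic space with the rank and determinant of $\F_\circ$ is anisotropic over $\bar k(X)$.
\smallskip

Condition (W2) says that $-\det a/\det\F_\circ$ is not a square in $\bar k(X)$. Our main result is the following.

\stm{Theorem 2.4 (higher Siegel--Weil formula).}{Assume {\rm(W1)} or {\rm(W2)}, and let $r\ge0$.

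{\rm(i)} Each $H^j_c(\M(\E,a))$ is finite dimensional, the eigenvalues of $\Gamma$ on it are integers, and {\rm(2.3.1)} converges absolutely.

{\rm(ii)} $\mathbf E_a(\E,s)$ is holomorphic at $s=0$, and
\[
\vol^r(\E,a)=(1+(-1)^r)\Bigl(\frac{2}{\log q}\frac{d}{ds}\Bigr)^r\mathbf E_a(\E,s)\Big|_{s=0}.
\]}

If $m>2n+2$, every $a$ satisfies (W1). Hence we obtain a modularity statement.

\stm{Corollary 2.5.}{Let $m>2n+2$ and fix $r$. The numbers $\vol^r(\E,a)$, for all $\E$ of rank $n$ and all $a$, are the Fourier coefficients, normalized as in {\rm1.5}, of a single automorphic form on $Mp_{2n}(\mathbf A)$.}

The proof of the theorem occupies Sections 3--6.

\section{Sheaves on the space of self-adjoint operators}

\para{3.1.}
Let $V$ be a quadratic space of dimension $d$, and $H=SO(V)$. Let $\mathfrak g^+$ and $\mathfrak g^-$ be the spaces of skew-adjoint and self-adjoint operators on $V$. Over $\bar k$ there are finitely many nilpotent $H$-orbits in $\mathfrak g^-$. The next estimate is due to Shoji and Yang [SY, Proposition 2.2 and (8.8.2)]. We include a proof of the case we need.

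\stm{Proposition 3.2.}{Let $x\in\mathfrak g^-$ be nilpotent. The variety of $x$-stable isotropic subspaces of $V$ has dimension at most $\dim Z_H(x)/2$.}

\begin{proof}
If $d\ge2$, then $\ker x$ contains a non-zero isotropic vector. This is clear for $x=0$, and otherwise we take a vector in $\ker x\cap\operatorname{Im}x$. By induction, each $x$-stable isotropic subspace belongs to a complete $x$-stable isotropic flag. So it suffices to bound the dimension of the variety $\mathscr B_x$ of such flags.

For a flag $f$, let $\mathfrak n_f^\pm$ be the space of nilpotent elements of $\mathfrak g^\pm$ preserving it. Two flags $f,f'$ are fixed by a common maximal torus $T_H$. The weights of $\mathfrak n_f^-$ are those of $\mathfrak n_f^+$, together with $[d/2]=\dim T_H$ weights of the form $\pm2\varepsilon_i$, and all have multiplicity one. The additional weight spaces span the Lie algebra of the group $\mathscr D$ of [SY]. Therefore the variety of triples $(y,f,f')$, with $y\in\mathfrak n_f^-\cap\mathfrak n_{f'}^-$ and $(f,f')$ in a given $H$-orbit, has dimension
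\[
\dim H-\dim T_H-\dim(\mathfrak n_f^+\cap\mathfrak n_{f'}^+)+\dim(\mathfrak n_f^-\cap\mathfrak n_{f'}^-)\le\dim H.
\]
Restricting $y$ to the orbit of $x$ gives $\dim H-\dim Z_H(x)+2\dim\mathscr B_x\le\dim H$.
\end{proof}

\para{3.3.}
Let $\Sigma$ be a smooth curve. Let $\mathcal Q_d$ be the stack of torsion sheaves $Q$ of length $d$ on $\Sigma$ with a perfect symmetric pairing as in 1.3. By taking residues, $Q$ is a quadratic space with a self-adjoint action of $\mathcal O_\Sigma$. For $\Sigma=\mathbf A^1$ we have $\mathcal Q_d=[\mathfrak g^-/O(V)]$. In general $\mathcal Q_d$ is \'etale locally of this form, so it is smooth of dimension $d$. We stratify it by Jordan type. If $Q=\bigoplus_xQ_x$, with $Q_x$ of length $d_x>0$, then the stratum of $Q$ has codimension
\begin{equation*}
\tag{3.3.1}
\sum_x\bigl(d_x-1+\dim\operatorname{Aut}Q_x\bigr).
\end{equation*}

Let $\mathcal P_d$ be the stack of pairs $(Q,\N)$, where $\N$ is an invertible sheaf on the divisor $D$ of $Q$ with a perfect pairing. Thus $\N$ is a square root of $\omega(D)|_D$, and $\mathcal P_d\to\mathcal Q_d$ is \'etale. Over the open substack where $D$ is reduced, the isotropic lines in $Q\oplus\N$ form a double cover of $D$. Let $\eta_x$ $(x\in D)$ be its sign local system, and put
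\[
K_i=\bigoplus_{I\subset D,\ |I|=i}\ \bigotimes_{x\in I}\eta_x\qquad(0\le i\le d).
\]
We also write $K_i$ for the intersection complex on $\mathcal P_d$ which extends this local system, and for its inverse images.

\stm{Proposition 3.4.}{For $(Q,\N)\in\mathcal P_d(k)$ we have
\[
\sum_i\Tr(\Fr,K_{i,(Q,\N)})\,T^i=\prod_v\Den_v(T^{\deg v}).
\]}

\begin{proof}
If $D$ is reduced, the left side is $\prod_v(1+s_vT^{\deg v})$, and the assertion is Lemma 1.4.

We next consider a linear model. Let $\Sigma=\mathbf A^1$ with coordinate $z$. Let $V$ have odd dimension $d$, and let $U$ be a quadratic space of dimension $d+1$ with $\det U=\det V$. Put $\varepsilon=1$ or $-1$ according as $U$ is split or not. For $x\in\mathfrak g^-$ take $\F_\circ=U[z]$, and $\E=V[z]$ with the form $\langle(z-x)\cdot,\cdot\rangle dz$. Then $Q=(V,x)$, and $\N$ is determined by $\det(z-x)$. This defines a smooth $H$-invariant map $\mathfrak g^-\to\mathcal P_d$. Let $\Den_j(x)$ be the coefficient of $T^j$ on the right side. Let $O_i\subset\mathfrak g^-$ be the $H$-orbit of square-zero elements of rank $i$. We show the following.

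\medskip\noindent
(3.4.1) \ For $j<d/2$, the function $\varepsilon^j\Den_j$ is a linear combination of the Fourier transforms of the characteristic functions of $O_0(k),\dots,O_j(k)$. The coefficients are rational functions of $q$, independent of $k$, with no pole at $q>1$.
\medskip

Call such coefficients \emph{universal}. The series $\Lambda$ of $\mathbf A^1$ has universal coefficients in $\varepsilon T$. The inner Gauss sum in (1.2.1) contributes $\varepsilon^jq^{(d+1)j/2}$. A principal part can be written as $R=\varphi^*(z-A)^{-1}\varphi$. Here $M_R$ is regarded as a quadratic space with a self-adjoint operator $A$, and $\varphi:V\to M_R$ is a linear map whose image generates $M_R$ over $k[A]$. So it is enough to prove the assertion for
\[
b_j(x)=\sum_{R\in\mathcal R_j(k)}\psi\bigl(\operatorname{tr}(x\varphi^*\varphi-\varphi^*A\varphi)\bigr).
\]
Let $b'_j(x)$ be the same sum over all triples $(M,A,\varphi)$ with $\dim M=j$, without the generating condition, each isomorphism class being divided by its number of automorphisms.

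For such a triple let $M'$ be the $k[A]$-span of $\varphi(V)$. Put $I=M'\cap M'^\perp$ and $M''=M'^\perp/I$, of dimensions $i$ and $l$. Then $M'/I=M_R$ for a unique $R$, and the summand depends only on $R$. Given $R$, the module $M'$ corresponds to a submodule of colength $i$ in $\ker(V[z]\to M_R)\simeq k[z]^d$. The number of these is universal. By Witt's theorem, the embedding $M'\subset M$ is determined by the class of $M''$, and it has $|O(M'')|\,q^{il+i(i-1)/2}$ automorphisms fixing $M'$. The operator $A|_{M'}$ has $q^{(i+l)(i+l+1)/2}$ self-adjoint extensions. The quotient of these two numbers is
\[
q^i\cdot q^{l(l+1)/2}/|O(M'')|,
\]
in which $q^i$ is again the excess $|\mathscr D_P(k)|$ of [SY]. None of this depends on $R$. Hence $\sum b'_jT^j$ is the product of $\sum b_jT^j$ and a universal series with constant term $1$. We may therefore replace $b_j$ by $b'_j$.

In $b'_j$, the sum over $A$ vanishes unless $\varphi\varphi^*=0$, that is, unless $W=\operatorname{Im}\varphi^*$ is isotropic. Then $y=\varphi^*\varphi$ lies in some $O_i$ with $i\le j$. Fix $y$. The number of isotropic $W\supset\operatorname{Im}y$ of a given dimension is universal, because $(\operatorname{Im}y)^\perp/\operatorname{Im}y$ has odd dimension. Given $W$, the map $\varphi$ is an isometric embedding into $M$ of $V/W^\perp$ with the form $\langle y\cdot,\cdot\rangle$. By Witt's theorem as before, the weighted number of pairs $(M,\varphi)$ is a sum over all classes $M''$ of a given dimension. It depends only on $i$, $j$ and $\dim W$. This proves (3.4.1).

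The closure of $O_i$ is resolved by the pairs $(y,W)$ with $W$ isotropic of dimension $i$ and $\operatorname{Im}y\subset W$. The fibres are isotropic Grassmannians of spaces of odd dimension, so the direct images are constant Tate sheaves on each orbit. By the decomposition theorem, the same holds for the cohomology sheaves of $\mathrm{IC}(\bar O_i)$. Hence in (3.4.1) we may replace the characteristic functions by the trace functions of the $\mathrm{IC}(\bar O_i)$. Let $S_i$ be the Fourier--Deligne transform of $\mathrm{IC}(\bar O_i)$. Up to shift it is a simple perverse sheaf.

The Grothendieck group of $\mathfrak g^-$ is free over $\mathbf Z[\mathbf L^{\pm1}]$, where $\mathbf L$ is the Tate twist. Its elements are determined by their trace functions over all $k_\nu$ ([La, 1.1.2]). On the regular semisimple locus, $\Den_j$ is the trace function of $K_j$. So on this locus a non-zero multiple of $[K_j]$, twisted by $\varepsilon^j$, lies in the span of $[S_0],\dots,[S_j]$.

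The stabilizer in $H$ of a regular semisimple element is the group of even sign changes. It acts on $K_i$ through the products of $i$ of the $d$ signs. These characters are distinct for $i<d/2$. Since $H$ is connected, $K_0,\dots,K_j$ have no common geometric constituent. Their classes are thus linearly independent, and it follows that none of $S_0,\dots,S_j$ vanishes on the regular semisimple locus. So each $S_i$ has full support. The relation between $[K_j]$ and the $[S_i]$ now involves only intersection complexes with full support, and therefore holds on all of $\mathfrak g^-$. We conclude:

\medskip\noindent
(3.4.2) \ In the linear model, the proposition holds modulo $T^{(d+1)/2}$.
\medskip

We return to the general case. Direct sum of pairs with disjoint supports is an \'etale map, so both sides are multiplicative over the points of $D$. Both sides are also unchanged by an \'etale map of curves which embeds $D$. A closed point of $\Sigma$ has an \'etale coordinate which preserves its residue field. Hence we may assume that $Q$ is supported at one closed point $v$ of $\mathbf A^1$.

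Choose an irreducible polynomial $p(z)$ of large degree, and put $V=Q\oplus k[z]/(p)$, with any pairing on the second summand. By Dirichlet's theorem we may arrange that $\dim V$ is odd, and prescribe whether $p(v)$ is a square. Then the linear model has the given pair $(Q,\N)$ at $v$. The factors at $p$ agree, so (3.4.2) gives the assertion at $v$ modulo an arbitrarily high power of $T$.
\end{proof}

\section{The Hitchin map in rank $m-1$}

\para{4.1.}
Let $\mathcal A$ be the stack of pairs $(\E,a)$ as in 1.3, with $d$ fixed. Let $f:\M\to\mathcal A$ be the family of the stacks $\M(\E,a)$. The operator $\Gamma=\Gamma_1$ acts on $Rf_!\Ql$. By 1.3 we have a map $\mathcal A\to\mathcal P_d$, and hence complexes $K_i$ on $\mathcal A$.

\stm{Proposition 4.2.}{The map $f$ is projective, and $Rf_!\Ql\simeq\bigoplus_{i=0}^dK_i$. The operator $\Gamma$ acts on $K_i$ by $d-2i$. Moreover $K_i\simeq K_{d-i}$ on $\mathcal A$.}

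\begin{proof}
First, $\mathcal A\to\mathcal Q_d$ is smooth. Let $(\E,a)$ be given over an Artin ring, and let $Q'$ be a lift of $Q$ to a nilpotent extension. On a formal disc at a point of $D$, lift $\E^\vee\to Q$ to a surjection from a free module $E'$ onto $Q'$. Lift $a^{-1}$ to a symmetric matrix $b$ of Laurent series which induces the pairing of $Q'$. Then $b$ maps $\ker(E'\to Q')$ to the dual of $E'$. This map is an isomorphism, since it is so modulo nilpotents. Thus $b^{-1}$ is a lift of $a$ with cokernel $Q'$. Over an affine open set disjoint from $D$, the orthogonal bundle $(\E,a)$ lifts. Any two lifts on a punctured disc are isomorphic, so these lifts can be glued. It follows that $\mathcal A\to\mathcal P_d$ is smooth as well.

The deformations of $(\E,\F,t)$ are governed by the complex
\[
\mathcal End(\E)\oplus\mathfrak{so}(\F)\to\mathcal Hom(\E,\F).
\]
This map is generically surjective, since $a$ is non-singular. Hence the obstruction group vanishes and $\M$ is smooth. Riemann--Roch gives $\dim\M=\dim\mathcal A$, because
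\[
\tbinom m2(g-1)-m\deg\E=\chi(S^2\E^*\otimes\omega).
\]

The exterior power $\wedge^{m-1}t$ gives an isometric map $\mathcal L\to\F$ orthogonal to $\E$. So $\E\oplus\mathcal L\subset\F\subset\E^\vee\oplus\mathcal L^\vee$, and the inclusion of $\mathcal L$ determines the isomorphism $\det\F\simeq\delta$. In this way $\M$ is the scheme of Lagrangian subsheaves of $Q\oplus\N$. In particular $f$ is projective.

A Lagrangian in $Q_x\oplus\N_x$ is given by isotropic submodules $I\subset Q_x$ and $I'\subset\N_x$, and an anti-isometry $I^\perp/I\simeq I'^\perp/I'$. As $\N_x$ is cyclic, there are finitely many choices once $I$ is fixed. By Proposition 3.2, twice the dimension of the fibre of $f$ is at most $\sum_x\dim\operatorname{Aut}Q_x$. This is smaller than (3.3.1) unless $D$ is reduced. Hence $f$ is small. So $Rf_!\Ql$ is the intersection complex of its restriction to the locus where $D$ is reduced, and $\Gamma$ is determined by its restriction to that locus.

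On that locus, $Rf_!\Ql=\bigotimes_{x\in D}(\Ql\oplus\eta_x)=\bigoplus K_i$. There $t$ is the inclusion of a subbundle, since otherwise $\det a$ would have a multiple zero. So the only line in $\F_x$ orthogonal to $\E$ is $\mathcal L_x$, and it is isotropic exactly on $D$. Thus $\HH=\M\times_{\mathcal A}D$ as schemes. It is \'etale over $\M$, and $\epsilon$ is its fundamental class. The modification at $x$ exchanges the two isotropic lines in $Q_x\oplus\N_x$. The sum of these $d$ involutions acts on $K_i$ by $d-2i$.

Finally, $K_{d-i}=K_i\otimes K_d$ on this locus, and the trace of Frobenius on $K_d$ is $\prod_vs_v$. The generic fibres of $\E\oplus\mathcal L$ and $\F_\circ$ have the same dimension and determinant. They fail to be isometric at $v$ exactly when $v\in D$ and $s_v=-1$. By Hilbert reciprocity, $\prod_vs_v=1$. This holds over every $k_\nu$, so $K_d$ is trivial by Chebotarev's theorem.
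\end{proof}

\section{Approximation}

\para{5.1.}
From now on $(\E,a)$ satisfies (W1) or (W2). The letter $C$ stands for positive constants depending only on $X$, $\F_\circ$, $\E$ and $a$. For $\F\in\Bun_G(\bar k)$, let $\mu_1\ge\dots\ge\mu_m$ be the Harder--Narasimhan slopes, repeated according to rank and diminished by $g-1$. We have $\mu_{m+1-i}=-\mu_i$. A modification changes $\mu_1$ by at most one. We write $\Y^{\le b}$ for the open substack of $\Y$ on which $\mu_1\le b$. It is of finite type.

\stm{Lemma 5.2.}{{\rm(i)} Under {\rm(W1)}, the locus in $\M(\E,a)$ with given slopes has dimension at most $C-(m-n-2)(\mu_1-\mu_2)-\mu_2$. Under {\rm(W2)}, $\mu_1$ is bounded. In both cases the locus $\mu_1>b$ has dimension at most $C-b$.

{\rm(ii)} $\dim H_c^{-J}(\M(\E,a))$ is bounded by a polynomial in $J$.}

\begin{proof}
Put $e=m-n$. Choose $c_0\ge0$ so large that $\Hom(\I,\E^\vee)=0$ and $\operatorname{Ext}^1(\E,\I)=0$ whenever all slopes of $\I$ exceed $c_0+g-1$. Let $\I\subset\F$ be the step of the filtration on which $\mu_i>c_0$, and let $j$ be its rank. Then $\I$ is isotropic and orthogonal to $t(\E)$. Under (W2) this forces $j=0$. Under (W1) it gives $j\le(m-\rk a)/2<e-1$.

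Consider the stratum on which $\I$ has a given Harder--Narasimhan type. Put $\F'=\I^\perp/\I$, and let $t':\E\to\F'$ be induced by $t$. The pairs $(\F',t')$ form a quotient stack $\Y_j$ of finite type. The graded pieces of $\I$ lie in stacks of semistable bundles. Up to twisting by line bundles, only finitely many such stacks occur. Given these data, $\F$ is obtained by successive extensions, which form torsors under vector bundle stacks. The lifts of $t'$ form a torsor under $\Hom(\E,\I)$. By Riemann--Roch, the extensions contribute $-\sum_{i\le j}(m-2i)\mu_i+O(1)$ to the dimension, and the lifts contribute $n\sum_{i\le j}\mu_i+O(1)$. So the stratum has dimension at most
\[
C-\sum_{i\le j}(e-2i)\mu_i=C-\sum_{l\le j}l(e-l-1)(\mu_l-\mu_{l+1}),
\]
where $\mu_{j+1}$ is to be read as $0$. Every coefficient $l(e-l-1)$ is at least $1$, and the first is $e-2$. This gives (i).

The same description shows that the cohomology of a stratum is, up to shift, that of one of finitely many quotient stacks. The Betti numbers of a quotient stack grow polynomially. By (i), the number of strata contributing in degree $-J$ is polynomial in $J$. This gives (ii).
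\end{proof}

\para{5.3.}
Let $\K\subset\ker a$ be a subbundle, defined over some $k_\nu$. Put $\bar\E=\E/\K$, $\bar n=\rk\bar\E$ and $e=m-\bar n$. Then $(\bar\E,a)$ again satisfies (W1) or (W2). Let $\Y\subset\M(\bar\E,a)$ be the stable open substack on which $t$ is injective as a map of sheaves. Applying 2.2 to $\bar\E$, we obtain operators on $H_c^*(\Y)$,
\[
\Gamma'=\Gamma_{c^{e-1}},\qquad\sigma=\Gamma_{\xi c^{e-2}}.
\]
We may also regard $\Y$ as the locus in $\M(\E,a)$ where $\ker t=\K$. There the section of $\E_x^*\otimes\ell_1$ takes values in the subbundle $\bar\E_x^*\otimes\ell_1$. So its localized Euler class acquires the factor $c_{\rm top}(\K_x^*\otimes\ell_1)$. Hence the operator $\Gamma$ attached to $\E$ is
\begin{equation*}
\tag{5.3.1}
\Gamma=\Gamma'-(\deg\K)\,\sigma\qquad\text{on }H_c^*(\Y).
\end{equation*}

Let $L$ be a line bundle of degree $-N$ on $X$. Let $u=e-1$, or, under (W1), $u=e-3$. Put $\tilde\E=\bar\E\oplus L^{\oplus u}$ and $\rho=muN$. Let $B$ be the affine space of forms on $\tilde\E$ which extend $a$, and $B^\circ$ the open set of non-singular ones. Let $\tilde\Y\to B^\circ$ be the family of the stacks $\M(\tilde\E,\tilde a)$.

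\stm{Proposition 5.4.}{Fix $J\ge0$. If $N$ is large, then for all $j\ge-J$ there is an isomorphism
\[
H_c^{j+2\rho}(\tilde\Y)(\rho)\simeq H_c^j(\Y).
\]
It commutes with Frobenius and carries $\Gamma_\eta$ to $\Gamma_{\eta(N\xi-c)^u}$. For $u=e-1$ it suffices that $N\ge C(J+1)$, with $C$ independent of $\K$.}

\begin{proof}
The fibre of $\tilde\Y\to\Y$ is open in $\Hom(L,\F)^u$. This space has dimension $\rho+u\,h$, where
\[
h=h^1(L^{-1}\otimes\F)=h^0(L\otimes\F)\le\sum_i\max(0,\mu_i+g-N).
\]
Suppose that the fibre is not empty. The step of the filtration on which $\mu_i>N+C$ is isotropic and orthogonal to $\tilde\E$. If $u=e-1$ it must be zero, so $h\le C$. If $u=e-3$ it has rank at most one, so $h\le\mu_1-\mu_2+C$. We apply Lemma 5.2 (i) to $\E$ in the first case, and to $\bar\E$ in the second. In both cases the part of $\tilde\Y$ with $\mu_1>b$ has dimension at most $\rho-b$ plus a constant. In the first case the constant is independent of $\K$. Thus, for $b$ larger than $J$ plus a constant, replacing $\Y$ and $\tilde\Y$ by $\Y^{\le b}$ and $\tilde\Y^{\le b}$ does not change the groups in question.

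Let $N\ge b+J'+C$. Over $\Y^{\le b+1}$ the spaces $\Hom(L,\F)^u$ form a vector bundle $\mathbf V$ of rank $\rho$, and evaluation at any $J'$ points is surjective. Take points $x$ at which $t_x$ is injective and $a_x$ has rank $\rk a$. Then $t(\bar\E_x)$ lies in a non-degenerate subspace of dimension $2\bar n-\rk a\le\bar n+u$. So degeneracy of the extended form at $x$ is a proper closed condition. Hence the complement of $\tilde\Y$ has codimension at least $J'$ in each fibre of $\mathbf V$. For $J'\ge J+C$, the Thom isomorphism gives the required isomorphism.

On $\HH$ the spaces $\Hom(L,\F^\flat)^u$ form a subbundle $\mathbf V^\flat$ of $h_i^*\mathbf V$, with quotient $(L_x^{-1}\otimes\ell_i)^{\oplus u}$. The Hecke correspondence for $\tilde\E$ is the total space of $\mathbf V^\flat$. The Thom class of $h_0^*\mathbf V$ restricts to the Thom class of $\mathbf V^\flat$ times the Euler class $(N\xi-c)^u$ of the quotient. The additional factor of $\epsilon$ for $\tilde\E$ is the class of $\mathbf V^\flat$ in $h_1^*\mathbf V$. It sends the Thom class of $\mathbf V^\flat$ to that of $h_1^*\mathbf V$. This proves the assertion on $\Gamma_\eta$.
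\end{proof}

\stm{Lemma 5.5.}{Every eigenvalue of $\sigma$ on $H_c^j(\Y)$ is $2$ or $-2$.}

\begin{proof}
Suppose first that $a$ is non-singular on $\bar\E$ and $e=2$ or $3$. Represent $\xi$ by a point $x$ at which $a$ is non-degenerate. The part $\HH_x$ of $\HH$ over $x$ is, through either $h_i$, the smooth bundle of isotropic lines in the orthogonal complement of $\bar\E_x$ in $\F_{i,x}$. On it we have $\sigma=h_{1!}(c^{e-2}h_0^*)$.

Let $e=2$, so that (W2) holds. The two isotropic lines are labelled by the points $y,\bar y$ over $x$ of the discriminant double cover. The corresponding modifications are mutually inverse automorphisms $\tau_y,\tau_{\bar y}$ of $\Y$. The double cover is geometrically connected, so the action $\tau$ of $\tau_y$ on cohomology is independent of $y$. Hence $\tau^2=1$ and $\sigma=2\tau$.

Let $e=3$. Then $\HH_x$ is a conic bundle. We have $c^2=h_0^*p=h_1^*p$, where $-p$ is the second Chern class of the orthogonal complement. Define $A_0,A_1$ by
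\[
h_0^*\beta=h_1^*A_0\beta+c\,h_1^*A_1\beta\qquad(\beta\in H_c^*(\Y)).
\]
These operators commute with $p$, and $\sigma=2A_0$. Exchanging $\F_0$ and $\F_1$ gives $h_1^*\beta=h_0^*A_0\beta-c\,h_0^*A_1\beta$. Substituting, we find $A_0^2-1=A_1^2p$. Now $p$ raises degrees, and $H_c^*(\Y)$ is bounded above. So $\sigma^2-4$ is nilpotent on each $H^j_c(\Y)$, with an exponent depending only on $j$ and $\dim\Y$.

In general, under (W1), take $u=e-3$. The previous case applies to every fibre of $\tilde\Y\to B^\circ$. By the Leray spectral sequence, $\Gamma_{\xi c}^2-4$ is nilpotent on each $H_c^j(\tilde\Y)$. Since $\xi^2=0$, Proposition 5.4 carries $\Gamma_{\xi c}$ to $(-1)^u\sigma$.
\end{proof}

From now on $u=e-1$. Put
\[
\lambda_\K=(m-1)(2g-2)+2\deg\E-4\deg\bar\E.
\]

\stm{Proposition 5.6.}{Let $j\ge-J$.

{\rm(i)} The eigenvalues of $\Gamma$ on $H_c^j(\Y)$ are of the form $\pm(\lambda_\K-2i)$, with integers $0\le i\le C(J+1)$.

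{\rm(ii)} Let $\lambda\in\mathbf Z$, and let $N$ be large in terms of $J$, $\lambda$ and $\deg\bar\E$. Then Frobenius has the same eigenvalues on the generalized $\lambda$-eigenspace of $\Gamma$ in $H_c^j(\Y)$ as on
\[
\bigoplus H_c^{j+2\rho}(B^\circ,K_i)(\rho).
\]
The sum is over the pairs consisting of a sign and an integer $i\ge0$ such that $\lambda_\K-2i=\pm\lambda$.}

\begin{proof}
Put $d_0=(m-1)(2g-2)-2\deg\bar\E$. The integer $d$ attached to $\tilde\E$ is $d_0+2uN$. By Propositions 4.2 and 5.4, for $N\ge C(J+1)$ we have
\begin{equation*}
\tag{5.6.1}
H_c^j(\Y)\simeq\bigoplus_{i=0}^dH_c^{j+2\rho}(B^\circ,K_i)(\rho),
\end{equation*}
and $(-1)^u(\Gamma'-uN\sigma)$ acts on the $i$-th summand by $d-2i$.

Restrict to a generalized eigenspace of Frobenius. For large real $N$, the eigenvalues of $\Gamma'-uN\sigma$ are given by Puiseux series of growth $O(N)$. Their second differences tend to zero, and they take integer values at large integers. Hence they are affine functions of $N$. Therefore the characteristic polynomial of $\Gamma'+\tau\sigma$ is, identically in $\tau$, a product of linear factors. The slopes are the eigenvalues of $\sigma$. By Lemma 5.5, we can write the eigenvalues of $\Gamma'+\tau\sigma$ as
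\[
\pm(d_0-2\tau-2i),
\]
with constants $i$. Taking the smallest admissible $N$ in (5.6.1), we see that each $i$ is an integer between $0$ and $C(J+1)$. Here we use that $\deg\bar\E$ is bounded below. By (5.3.1), the value $\tau=-\deg\K$ gives (i).

For large $N$, all these $i$ are smaller than $d/2$. So the sign and $i$ can be read off from the eigenvalue $\pm(d-2i)$ at $\tau=-uN$. The corresponding summand of (5.6.1) is that of $K_i$ or of $K_{d-i}\simeq K_i$. This gives (ii).
\end{proof}

\section{Determination of the volumes}

\para{6.1.}
For $\K$ defined over $k_\nu$, let $\beta_i(\K)$ be the coefficient of $T^i$ in $\Lambda(T)\alpha(T;\bar\E,a)$, formed over $k_\nu$. Put
\[
\kappa(\K)=\tbinom m2(g-1)+\chi(S^2\bar\E)-m\deg\bar\E.
\]
For large $N$, Riemann--Roch gives $\dim B-\rho=\kappa(\K)$. By (1.5.1) we have $\mathbf E_a(\E,s)=\sum_\lambda c_\lambda(1)q^{\lambda s/2}$, where
\begin{equation*}
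\tag{6.1.1}
c_\lambda(\nu)=\sum_{\K,\,i:\ \lambda_\K-2i=\lambda}q^{\nu\kappa(\K)}\beta_i(\K),
\end{equation*}
and $\K$ runs over the subbundles of $\ker a$ defined over $k_\nu$. Since $\deg\bar\E$ is bounded below, $c_\lambda=0$ for large $\lambda$. For each $\lambda$, only a bounded family of $\K$ occurs. By (1.2.1) and the trace formula, $c_\lambda(\nu)$ is a finite sum $\sum n_\gamma\gamma^\nu$ with $n_\gamma\in\mathbf Z$.

\stm{Lemma 6.2.}{Fix $i$, $J$, and the rank and degree of $\K$. If $N$ is large, then as $\nu\to\infty$, uniformly in $\K$,
\[
q^{-\nu\rho}\sum_{\tilde a\in B^\circ(k_\nu)}\Tr(\Fr_{\tilde a},K_i)=q^{\nu\kappa(\K)}\beta_i(\K)+O(q^{-\nu J}).
\]}

\begin{proof}
By Proposition 3.4, the summand is the coefficient of $T^i$ in $\Lambda(T)\alpha(T;\tilde\E,\tilde a)$. This coefficient makes sense for all $\tilde a\in B(k_\nu)$. By (1.2.1) it is $O(q^{\nu C_i})$, where $C_i$ depends only on $i$ and $m$.

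At a point where $a$ has its generic rank, $a$ admits a non-degenerate extension, because $u\ge\bar n-\rk a$. Evaluating at many such points, we see that the codimension of $B-B^\circ$ tends to infinity with $N$. So we may sum over $B$ instead of $B^\circ$.

A principal part $R$ of length at most $i$ has poles bounded by a divisor of degree at most $i$. For large $N$, the entries of $\tilde a$ involving $L$ take arbitrary jets along such a divisor. Hence the average of $\psi(-\langle\tilde a,R\rangle)$ over $B$ vanishes, unless $R$ comes from $S^2\bar\E$. The remaining terms give $\beta_i(\K)$.
\end{proof}

\para{6.3.}
We prove Theorem 2.4 (i). Partition $\M(\E,a)$ according to the rank and degree of $\K=\ker t$. Each part is stable and locally closed. It maps, by a map $\pi$, to the scheme $Y$ of subbundles of $\ker a$ with these invariants. The fibres of $\pi$ are the stacks $\Y$ of 5.3.

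Since $\bar\E$ is a quotient of $\E$ and embeds in $\F$, we have $-C\le\deg\bar\E\le C(\mu_1+1)$. Also $\dim Y\le C(|\deg\bar\E|+1)$, since the tangent space of $Y$ is contained in $\Hom(\K,\bar\E)$. For a fixed rank, the union of the parts on which $\deg\bar\E$ is below a given bound is closed in the union of all of them. By Lemma 5.2, only the parts with $\deg\bar\E\le C(J+1)$ contribute to the cohomology in degrees $\ge-J$. The Leray spectral sequence and Proposition 5.6 (i) now give:

\medskip\noindent
(6.3.1) \ The eigenvalues of $\Gamma$ on $H_c^{-J}(\M(\E,a))$ are integers of absolute value at most $C(|J|+1)$.
\medskip

By Deligne's theorem, applied to approximations of quotient stacks by varieties, the eigenvalues of $\Fr$ on $H_c^j$ have absolute value at most $q^{j/2}$. Together with Lemma 5.2 (ii), this proves (i).

\para{6.4.}
We prove Theorem 2.4 (ii). Let $H^j_\lambda$ be the generalized $\lambda$-eigenspace of $\Gamma$ in $H_c^j(\M(\E,a))$, and put $t_\lambda(\nu)=\sum_j(-1)^j\Tr(\Fr^\nu,H^j_\lambda)$. We claim that
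\begin{equation*}
\tag{6.4.1}
t_\lambda(\nu)=c_\lambda(\nu)+c_{-\lambda}(\nu).
\end{equation*}

Fix $\lambda$ and $J$. In what follows we neglect terms which are $O(q^{-\nu J})$ as $\nu\to\infty$. Cohomology in sufficiently negative degrees is then negligible. Choose a finite set of parts as in 6.3, containing all those which occur in $c_{\pm\lambda}$, and such that the union of the others has very negative dimension. By the long exact sequences and the trace formula on each $Y$, we may replace $t_\lambda(\nu)$ by
\[
\sum_Y\ \sum_{\K\in Y(k_\nu)}\ \sum_{j\ge-J'}(-1)^j\Tr\bigl(\Fr_\K,(R^j\pi_!\Ql)_\lambda\bigr),
\]
where $J'$ is large. By Proposition 5.6 (ii), for a fixed large $N$ the stalks may be replaced by the groups $H_c^{j+2\rho}(B^\circ,K_i)(\rho)$ with $\lambda_\K-2i=\pm\lambda$. These are direct summands of the cohomology of the schemes $\tilde\Y$, which form a family of finite type over $Y$. So by Deligne's theorem the degrees $j<-J'$ may be included, with a negligible error. The trace formula on $B^\circ$ and Lemma 6.2 then turn the sum into $c_\lambda(\nu)+c_{-\lambda}(\nu)$.

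Thus the difference of the two sides of (6.4.1) is $O(q^{-\nu J})$ for every $J$. It is an absolutely convergent sum $\sum n_\gamma\gamma^\nu$, with only finitely many $\gamma$ outside any disc around $0$. Considering the terms of largest absolute value, we see that all $n_\gamma$ vanish. This proves (6.4.1).

By (6.3.1) and Lemma 5.2 (ii), $t_\lambda(1)$ decreases exponentially with $|\lambda|$. For $\lambda\ll0$ we have $c_\lambda=t_\lambda$, and for $\lambda\gg0$ we have $c_\lambda=0$. So the series $\sum c_\lambda(1)q^{\lambda s/2}$ converges in a half-plane containing $s=0$ in its interior. Finally
\[
\vol^r(\E,a)=\sum_\lambda\lambda^rt_\lambda(1)=(1+(-1)^r)\sum_\lambda\lambda^rc_\lambda(1),
\]
which is the formula in (ii). Theorem 2.4 is proved. \qed

\para{Remark 6.5.}
For $r=0$ the theorem is the classical Siegel--Weil formula. The Tamagawa number $2$ of $G$ appears as the number of signs in Lemma 5.5. We make no claim outside (W1) and (W2), where (2.3.1) may diverge already for $r=0$.

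\section{Proper special cycles}

\para{7.1.}
As in [FYZ2], we regard $\M(\E)$ and $\HH$ as the derived vector bundles attached to $R\Gamma(\E^*\otimes\F)$ and $R\Gamma(\E^*\otimes\F^\flat)$. Taking derived fibre products gives $\mathcal Z^r(\E,a)$ a virtual class $[\mathcal Z^r(\E,a)]$. Under (W2) this class has dimension $r$. Let $\ell^{(1)},\dots,\ell^{(r)}$ be the line bundles at the legs.

\stm{Proposition 7.2.}{Assume {\rm(W2)}. Then $\mathcal Z^r(\E,a)$ is a proper Deligne--Mumford stack, and
\[
\deg\bigl(c_1(\ell^{(1)})\cdots c_1(\ell^{(r)})\cap[\mathcal Z^r(\E,a)]\bigr)=\vol^r(\E,a).
\]
Hence this degree is given by Theorem {\rm2.4 (ii)}.}

\begin{proof}
Choose a scheme $S$ of finite type, smooth over $\Bun_{GL_n}$, with a $k$-point mapping to $\E$. Let $A\to S$ be the scheme of forms satisfying (W2), which is an open condition. Let $f:M\to A$ be the family of the stacks $\M(\E,a)$. As in 4.2, the obstruction groups vanish and $M$ is smooth. As in 5.2, it is of finite type.

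An infinitesimal automorphism is a skew endomorphism of $\F$ which kills $\E$. On the generic orthogonal complement $W$ of $\E$, its square is a constant scalar. Since $W$ is geometrically anisotropic, the endomorphism is zero. So $M$ is a Deligne--Mumford stack.

We check that $f$ is proper. Let a point of $A$ be given over a discrete valuation ring $\mathsf R$, and a point of $M$ over its fraction field. Let $\zeta$ be the generic point of the special fibre of $X_{\mathsf R}$. At $\zeta$ the form $a$ is non-degenerate, and the discriminant of $W$ is a unit with non-square reduction. After a ramified quadratic extension of $\mathsf R$, the plane $W$ has a self-dual lattice at $\zeta$. This lattice is unique, because its reduction is anisotropic. So $\F$ extends uniquely over $\zeta$. It then extends uniquely, together with its form, its determinant and $t$, over the remaining points of the regular surface $X_{\mathsf R}$, which have codimension two. Thus $f$ is proper, and so is $\mathcal Z^r(\E,a)$.

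We now use [YZ, Proposition A.12]. Let $M$ be a smooth separated Deligne--Mumford stack, proper over a scheme $A$. Let $\gamma$ be a cycle of dimension $\dim M$ on a self-correspondence of $M$ over $A$ with proper representable projections. That proposition states that the part over $a\in A(k)$ of the refined intersection of $\gamma$ with the graph of Frobenius has degree $\Tr(\Fr\circ\gamma,(Rf_!\Ql)_a)$.

We take for $\gamma$ the $r$-fold composite of $c\cap[\HH]$, where $[\HH]$ is the localized top Chern class of 2.2. It acts by $\Gamma^r$. The fixed locus of Frobenius on $S$ is $S(k)$, and this intersection is transversal. So by base change for virtual classes, the part of the refined intersection over $(\E,a)$ is the class in the statement.
\end{proof}

\bigskip
\begin{center}{\sc Appendix}\end{center}
\medskip

We write out three cases of the formula. Let $r$ be even, and put $\partial=(2/\log q)\,d/ds$. Derivatives are taken at $s=0$.

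\medskip\noindent
$\bullet$ $n=0$. Here $E_a=1$, and the volume of the stack of shtukas is
\[
2\,\partial^r\bigl(q^{(m/2+s)(m-1)(g-1)}\Lambda(q^{-s})\bigr).
\]
This is the situation of [FYZ3].

\medskip\noindent
$\bullet$ $m=3$, $n=1$. Suppose that $a$ has a reduced divisor of degree $d>0$, and put $\kappa=d/2+g-1$. Let $\chi_a$ be the character of the discriminant double cover. Then $\Lambda\alpha=L(s+1,\chi_a)$, and the degree in Proposition 7.2 is
\[
2\,\partial^r\bigl(q^{\kappa(s+1)}L(s+1,\chi_a)\bigr).
\]

\medskip\noindent
$\bullet$ $m\ge6$ even, $n=1$, $a=0$. Let $\chi$ be the character $v\mapsto\varepsilon_v$. Then
\[
E_0(\E,s)=q^{s\deg\E}+q^{1-g+(2-m-s)\deg\E}\,\frac{L(s+m/2-1,\chi)}{L(s+m/2,\chi)}.
\]
The first term comes from the locus $t=0$, and the second from the non-zero isotropic maps $t$.

\end{document}
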